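\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ques}[Th]{Question}
\newtheorem{Ex}[Th]{Example}

\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
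\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\AH}{AH}

\begin{document}

\title[Prismatic Cohomology and Formal Groups]{Prismatic Cohomology and the Formal Groups of De~Rham--Witt Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
Over any orientable prism $(A,I)$ with $A/I$ $p$-torsion-free, we construct a canonical filtration on prismatic cohomology whose graded pieces are obtained from de~Rham--Witt forms by a tensor product over the Cartier ring. We deduce that the integral $p$-adic \'etale cohomology of the generic fibre of any smooth formal scheme is built from Tate modules of complexes of Cartier modules. For a proper scheme, these are complexes of $p$-divisible formal groups exactly when the special fibre is Hodge--Witt. In that case \'etale cohomology modulo $p^n$ is an iterated extension of Tate twists of finite flat group schemes, with no restriction on $p$, the dimension, the ramification or the torsion.
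\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Y$ be a smooth proper variety over a perfect field of characteristic $p$. The de~Rham--Witt complex \cite{Il} cuts the crystalline cohomology of $Y$ into pieces $R\Gamma(Y,W\Omega^i)$, each of which is a complex of Cartier modules. In this sense crystalline cohomology is made of formal groups, an idea due to M.~Artin and B.~Mazur \cite{AM} for $i=0$ and to S.~Bloch \cite{Bl} in general. This paper proves the corresponding statement in mixed characteristic, for the prismatic cohomology of B.~Bhatt and P.~Scholze \cite{BS} and for integral $p$-adic \'etale cohomology.

Let $(A,I)$ be a prism with $A/I$ $p$-torsion-free, and put $I_r=I\phi(I)\cdots\phi^{r-1}(I)$. If $A$ is perfect, the cohomology groups of the prismatic complex modulo $I_r$ are the continuous de~Rham--Witt forms of Langer--Zink \cite{LZ}, by \cite{BMS} and \cite{Mo}. For a general prism, S.~Molokov \cite{Mo} constructs ring maps $W_r(A/I)\to A/I_r$. He also reports, following Scholze, that extension of scalars along these maps does not give the right answer. This leaves the following question.

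\begin{Ques}
Can prismatic cohomology over an imperfect prism, and the $p$-adic \'etale cohomology of the generic fibre, be built from de~Rham--Witt forms, and through them from formal groups?
\end{Ques}

We show that they can. The key is to extend scalars from the Cartier ring instead of the ring of Witt vectors.

Let $R$ be a $p$-complete $p$-torsion-free ring, and let $\E=\E_R$ be its Cartier ring, which is topologically generated by $W(R)$, $F$ and $V$. For a $p$-completely smooth $R$-algebra $S$, let $\hM^i(S)$ be the completed quotient of $W\Omega^i_{S/R}$ by the $\E$-submodule generated by exact forms. Thus $\hM^0(S)=W(S)$. If $A/I$ is an $R$-algebra, Molokov's maps turn
\[
N_A=\bigoplus_{r\geq1}I_r^{-1}/A
\]
into an $(A,\E)$-bimodule with a Frobenius (Definition~\ref{bimodule}). For $M\in D(\E)$ we put
\[
\D_A(M)=(N_A\otimes^L_\E M)^\wedge_{(p,I)}[-1].
\]
This plays the role of the Dieudonn\'e module of $M$ over $A$. We write $\Prism_S$ for the prismatic cohomology of $S\widehat\otimes_RA/I$ relative to $A$, and $\{i\}$ for the Breuil--Kisin twist. Our first result is the following comparison.

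\begin{Th}\label{prismatic}
Let $(A,I)$ be an orientable prism such that $A/I$ is a $p$-torsion-free $R$-algebra.
\begin{enumerate}[(i)]
\item For every $p$-completely smooth $R$-algebra $S$, there is an isomorphism
\[
\bigl(N_A\otimes^L_\E\hM^i(S)\bigr)^\wedge_p\{-i\}\simeq H^i\Bigl(\bigl(\varinjlim_r\Prism_S\otimes^L_AI_r^{-1}/A\bigr)^\wedge_p\Bigr).
\]
\item For every smooth formal scheme $X$ over $R$, the complex $R\Gamma_{\Prism}(X_{A/I}/A)$ has a finite increasing filtration with
\[
\gr_iR\Gamma_{\Prism}(X_{A/I}/A)\simeq\D_A\bigl(R\Gamma(X,\hM^i)\bigr)\{-i\}[-i].
\]
\end{enumerate}
The filtration and the isomorphisms are compatible with Frobenius and functorial in $S$, $X$ and $(A,I)$.
\end{Th}

Now let $K$ be a complete discretely valued extension of $\mathbb{Q}_p$ with perfect residue field $k$, completed algebraic closure $C$ and Galois group $G_K$. Let $\hW(\cO_C)$ be the group of Witt vectors whose components lie in the maximal ideal and tend to zero. For $M\in D(\E_{\cO_K})$ we put
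\[
T_pM=\bigl(\hW(\cO_C)\otimes^L_\E M\bigr)^\wedge_p[-1].
\]
If $M$ is the Cartier module $M(G)$ of a $p$-divisible formal group $G$, this is the usual Tate module of $G$.

\begin{Th}\label{etale}
For every smooth formal scheme $X$ over $\cO_K$, the complex $R\Gamma_{\text{\rm\'et}}(X_C,\Z_p)$ has a functorial finite $G_K$-equivariant filtration with
\[
\gr_iR\Gamma_{\text{\rm\'et}}(X_C,\Z_p)\simeq T_p\bigl(R\Gamma(X,\hM^i)\bigr)(-i-1)[-i].
\]
\end{Th}

The third result determines when these Cartier modules come from $p$-divisible groups. Recall that a smooth proper variety $Y$ over $k$ is \emph{Hodge--Witt} if all $H^j(Y,W\Omega^i)$ are finitely generated over $W(k)$ \cite[IV.4]{IR}. Curves, ordinary varieties and K3 surfaces of finite height are examples.

\begin{Th}\label{HW}
Let $X$ be a smooth proper formal scheme over $\cO_K$. Then $X_k$ is Hodge--Witt if and only if, for every $i$, there is a bounded complex $G_i^\bullet$ of $p$-divisible formal groups over $\cO_K$ with $R\Gamma(X,\hM^i)\simeq M(G_i^\bullet)$. In this case:
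\begin{enumerate}[(i)]
\item The special fibre of $G_i^\bullet$ has Cartier complex $R\Gamma(X_k,W\Omega^i)$, and
\[
\gr_iR\Gamma_{\text{\rm\'et}}(X_C,\Z_p)\simeq T_pG_i^\bullet(-i-1)[-i].
\]
\item Over the Breuil--Kisin prism $\mathfrak S$, the piece $\gr_iR\Gamma_{\Prism}(X/\mathfrak S)\{i\}$ is a bounded complex of finite free Breuil--Kisin modules of height at most one.
\item For all $m$ and $n$, the Galois module $\gr_iH^m_{\text{\rm\'et}}(X_C,\Z/p^n)(i+1)$ is the generic fibre of a finite flat group scheme over $\cO_K$.
\item Suppose that the crystalline cohomology of $X_k$ is torsion-free. Then $H^j(X,\hM^i)$ is the Cartier module of a $p$-divisible formal group $\Phi^{i,j}$ over $\cO_K$, the special fibre of $\Phi^{i,j}$ has Cartier module $H^j(X_k,W\Omega^i)$, and
\[
\gr_iH^{i+j}_{\text{\rm\'et}}(X_C,\Z_p)\simeq T_p\Phi^{i,j}(-i-1).
\]
\end{enumerate}
\end{Th}

The group $\Phi^{0,j}$, with Cartier module $H^j(X,W\cO_X)$, is the formal group of Artin and Mazur. Part~(iv) supplies its analogues for all slopes and shows that together they account for the whole of integral \'etale cohomology.

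Let us compare these results with earlier work. For ordinary reduction, a filtration of this kind is due to Bloch and K.~Kato \cite{BK}. The expectation that Hodge--Witt reduction leads to $p$-divisible groups goes back to Kato \cite{Ka}, whose syntomic methods need the degrees to be small compared with $p$. With $\mathbb{Q}_p$-coefficients, a filtration as in~(iv) can also be obtained from the crystalline comparison theorem and \cite{Ki}. What is new in Theorem~\ref{HW} is the geometric construction of the groups and the integral statement, which allows torsion and has no restriction on $p$, the dimension or the ramification. To our knowledge, Theorems~\ref{prismatic} and~\ref{etale} are new. They describe the graded pieces only, and we make no claim about the extensions between them.

Over a perfect field, the subsheaf of $W\Omega^i$ by which we divide was studied by Illusie--Raynaud \cite{IR}, and related formal groups appear in \cite{St}. Recent work relating de~Rham--Witt forms to prismatic cohomology in other directions includes \cite{Wa} for the $q$-de~Rham prism, \cite{An} for iterated Nygaard filtrations, and \cite{Zh} for $F$-gauges in characteristic $p$.

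\subsection{Conventions}
Formal schemes are $p$-adic, quasi-compact and separated. Derived categories are regarded as $\infty$-categories, and $G_K$ acts on complexes as an abstract group. For a complex $M$, the symbols $M/p$ and $M/V$ denote cones, and completions are derived. A complex is \emph{discrete} if its cohomology lies in degree zero. For a functor $\mathcal F$ on $R$-algebras, $L\mathcal F$ is its left Kan extension from finitely generated polynomial algebras.

\section{Prisms and Cartier modules}

This section fixes notation and constructs the bimodule $N_A$.

\subsection{Transversal prisms}\label{transversal}
A prism $(A,I)$ is \emph{transversal} if $A/I$ is $p$-torsion-free. We assume that $I=(\xi)$ is principal, although no construction will depend on $\xi$. Put $\xi_r=\xi\phi(\xi)\cdots\phi^{r-1}(\xi)$, so that $I_r=(\xi_r)$. We use the following facts about transversal prisms from \cite[Section~3]{AL} and \cite[Section~2.2]{BL}.

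The sequence $(p,\xi)$ is regular. Hence any product of elements $\phi^j(\xi)$ is a non-zero-divisor with $p$-torsion-free quotient. For $l>j$, the element $\phi^l(\xi)$ is $p$ times a unit modulo $\phi^j(\xi)$. Therefore
\begin{equation}\label{CRT}
A/I_r\subset A/I_r[1/p]=\prod_{0\leq j<r}A/\phi^j(I)[1/p],
\end{equation}
and similarly for $\phi(I_r)$.

The Breuil--Kisin twist $A\{1\}$ is the limit of the modules $I_r/I_r^2$ along the natural maps divided by $p$. It is invertible, and $A\{1\}/I_r=I_r/I_r^2$. The inclusions $I_{r+1}\subset\phi(I_r)$ induce a map $A\{1\}\to\phi^*A\{1\}$, whose dual is the Frobenius of $A\{-1\}$.

\begin{Prop}[{\cite[Proposition~3.1 and Appendix~A]{Mo}; see also \cite{Su}}]\label{Molokov}
For every oriented prism there are functorial ring maps $\lambda_r\colon W_r(A/I)\to A/I_r$. The composite of $\lambda_r$ with the canonical map $A\to W_r(A/I)$ is $\phi^{r-1}$. If the prism is transversal, $\lambda_r$ is determined by
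\[
\lambda_r(x)\equiv\phi^j(w_{r-1-j}(x))\pmod{\phi^j(I)},\qquad 0\leq j<r,
\]
where $w_n$ is the $n$-th ghost component.
\end{Prop}

Put $\pi_r=\lambda_{r+1}(V1)$. It lies in $\phi^r(I)/I_{r+1}$ and is congruent to $p$ modulo $I_r$. For $x\in W(A/I)$, a comparison of components in \eqref{CRT} gives
\begin{equation}\label{identities}
\begin{gathered}
\lambda_{r+1}(x)\equiv\lambda_r(Fx)\pmod{I_r},\qquad\lambda_{r+1}(Vx)=\pi_r\lambda_r(x),\\
\lambda_{r+1}(x)\equiv\phi(\lambda_r(x))\pmod{\phi(I_r)}.
\end{gathered}
\end{equation}

\subsection{Cartier modules}
Let $R$ be a $\Z_{(p)}$-algebra. The Cartier ring $\E=\E_R$ is the $V$-adic completion of the ring generated by $W(R)$, $F$ and $V$, subject to
\begin{equation}\label{relations}
FV=p,\quad VxF=V(x),\quad Fx=F(x)F,\quad xV=VF(x)\qquad(x\in W(R)).
\end{equation}
Its elements are uniquely written as $\sum V^n[a_{nm}]F^m$, with finitely many $m$ for each $n$. For $M\in D(\E)$ we put
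\[
\Lie M=(\E/V\E)\otimes^L_\E M=M/V\in D(R).
\]
We call $M$ \emph{$V$-complete} if $M\simeq R\varprojlim M/V^r$. If $M$ is $V$-complete and $\Lie M$ lies in $D^{\leq0}$, is discrete, or is zero, then the same is true of $M$.

For a nil $R$-algebra $\mathfrak n$, let $\hW(\mathfrak n)$ be the group of Witt vectors with finitely many non-zero components. It is a right $\E$-module: $W(R)$ acts by multiplication, $wF=V(w)$ and $wV=F(w)$. By a formal group we mean a commutative formal Lie group of finite dimension.

\begin{Th}[{Cartier, see \cite[Chapter~IV]{Zi}}]\label{Cartier}
Let $R$ be local. The functor $G\mapsto M(G)$ is an equivalence between formal groups over $R$ and $V$-complete $\E$-modules $M$ such that $\Lie M$ is a finite free module in degree zero. If $G$ has dimension $g$, there is a resolution $0\to\E^g\to\E^g\to M(G)\to0$. For every nil $R$-algebra $\mathfrak n$ one has $\hW(\mathfrak n)\otimes^L_\E M(G)=G(\mathfrak n)$.
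\end{Th}

Take $R=\cO_K$ and $\mathfrak n=\mathfrak m_C/p^s\cO_C$, and pass to the limit over $s$ using the resolution. This gives $\hW(\cO_C)\otimes^L_\E M(G)=G(\mathfrak m_C)$. If $G$ is $p$-divisible, this group is divisible, so $T_pM(G)=T_pG$. Recall also that $G$ is $p$-divisible if and only if $M(G_k)$ is finitely generated over $W(k)$, and that such $G$ are the same as connected $p$-divisible groups \cite{Ta}.

\subsection{The bimodule}
Let $R$ be $p$-complete and $p$-torsion-free, and let $(A,I)$ be a transversal prism with a map $R\to A/I$. Put $U_r=I_r^{-1}/A$ and $U=\bigcup_rU_r$, with $U_0=0$. Frobenius maps $U_r$ into $\phi(I_r)^{-1}/A\subset U_{r+1}$.

\begin{Def}\label{bimodule}
Let $N_A=\bigoplus_{r\geq1}U_re_r$. For $b\in U_r$ and $x\in W(R)$, set
\begin{gather*}
(be_r)x=\lambda_r(x)be_r,\qquad(be_r)F=be_{r+1},\qquad(be_r)V=\pi_{r-1}be_{r-1},\\
\phi(be_r)=\phi(b)e_{r+1}.
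\end{gather*}
\end{Def}

The first line of \eqref{identities} gives the relations \eqref{relations}. Since $V$ is locally nilpotent, $N_A$ is an $(A,\E)$-bimodule. The second line of \eqref{identities}, applied to $x$ and to $V1$, shows that $\phi$ commutes with $\E$. Note that $N_A$ and $U$ are $p$-torsion-free.

Write $R_0=R/p$, and let $\Fr^*$ denote extension of scalars along the Frobenius of $R_0$.

\begin{Lemma}\label{devissage}
Let $M\in D(\E)$ and $L=(\Lie M)/p$.
\begin{enumerate}[(i)]
\item If $L=0$, then $(N_A\otimes^L_\E M)/p=0$.
\item If $L$ is a flat $R_0$-module in degree zero and $F\colon\Fr^*L\to L$ is injective with flat cokernel, then $(N_A\otimes^L_\E M)/p$ is discrete.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{relations}, the subgroup $p\E+V\E$ is a two-sided ideal. The quotient is the twisted polynomial ring $R_0[F]$, and $L=R_0[F]\otimes^L_\E M$. The same relations show that the kernels of the powers of $V$ on $N_A/p$ are submodules. They exhaust $N_A/p$. Each successive quotient $N'$ is a right $R_0[F]$-module, so
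\[
N'\otimes^L_\E M=N'\otimes^L_{R_0[F]}L.
\]
This proves~(i).

In case~(ii), the standard flat resolution of $L$ over $R_0[F]$ identifies this complex with
\[
N'\otimes_{R_0}\Fr^*L\to N'\otimes_{R_0}L,\qquad n\otimes(1\otimes l)\mapsto n\otimes Fl-nF\otimes l.
\]
The module $N'$ is graded by the index $r$. The first term of the differential preserves the grading and is injective by hypothesis, while the second raises the grading. Hence the differential is injective.
\end{proof}

\begin{Ex}\label{Gm}
The element $1\in W(R)$ defines a map from the cone of right multiplication by $F-1$ on $\E$ to $W(R)$. It is an isomorphism on $\Lie$. The cone of $F-1$ on $N_A$ is $\varinjlim U_r=U$. Hence the map $N_A\otimes^L_\E W(R)\to U$ given by $be_r\otimes x\mapsto\lambda_r(x)b$ is an isomorphism modulo $p$.
\end{Ex}

\section{De~Rham--Witt forms modulo exact forms}

In this section, we define the Cartier modules $\hM^i$ and compute their Lie algebras.

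\subsection{The definition}
Let $R$ be a $\Z_{(p)}$-algebra and $S$ an $R$-algebra. The Langer--Zink complex $W_r\Omega^*_{S/R}$ is a differential graded $W_r(R)$-algebra generated by $W_r(S)$. It has surjective restriction maps and operators $F$ and $V$, with $F$ multiplicative and
\[
FV=p,\quad FdV=d,\quad dF=pFd,\quad V(\omega F\eta)=V(\omega)\eta,\quad Fd[x]=[x]^{p-1}d[x].
\]
Thus $\E$ acts on the pro-system $(W_r\Omega^i_{S/R})_r$ and on its limit $W\Omega^i_{S/R}$. For $n<r$, the ghost map $w_n\colon W_r\Omega^*_{S/R}\to\Omega^*_{S/R}$ is $F^n$ followed by restriction. It is multiplicative, and
\begin{equation}\label{ghost}
w_nF=w_{n+1},\qquad w_{n+1}V=pw_n,\qquad w_0V=0,\qquad dw_n=p^nw_nd.
\end{equation}

\begin{Def}
Let $\M^i_r(S)$ be the quotient of $W_r\Omega^i_{S/R}$ by the image of $\E\cdot dW\Omega^{i-1}_{S/R}$, that is, by the subgroup generated by the forms $V^n([a]F^md\eta)$ with $a\in R$. We define $\E$-modules
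\[
\M^i(S)=\varprojlim_r\M^i_r(S),\qquad\hM^i(S)=\varprojlim_{r,s}\M^i_r(S)/p^s\M^i_r(S).
\]
\end{Def}

\begin{Lemma}\label{formal}
The functors $\M^i_r$ have the following properties.
\begin{enumerate}[(i)]
\item The sequence $\M^i_r(S)\xrightarrow{V}\M^i_{r+1}(S)\to\M^i_1(S)\to0$ is exact.
\item For $\varpi\in R$, the group $\M^i_r(S/\varpi)$, formed over $R/\varpi$, is the quotient of $\M^i_r(S)$ by $\sum_nV^n[\varpi]\M^i_{r-n}(S)$.
\item One has $H^0(L\M^i_r(S))=\M^i_r(S)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The subgroup $VW_r\Omega^*+dVW_r\Omega^*$ is a differential graded ideal of $W_{r+1}\Omega^*$. The quotient is generated by $S$ and maps onto $\Omega^*_{S/R}$, so it equals $\Omega^*_{S/R}$. This gives~(i).

For an ideal $J\subset S$, the kernel of $W_r\Omega^*_{S/R}\to W_r\Omega^*_{(S/J)/R}$ is the differential graded ideal generated by $W_r(J)$ \cite[Lemma~10.9]{BMS}. For $J=\varpi S$ this kernel is $J'+dJ'$, where $J'$ is the ideal $\sum_nV^n([\varpi]W_{r-n}\Omega^*)$. This gives~(ii).

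The same description of kernels shows that $W_r\Omega^i$ commutes with reflexive coequalizers. It also commutes with filtered colimits. Both properties pass to the cokernel $\M^i_r$, which gives~(iii).
\end{proof}

\subsection{Polynomial algebras}
Let $P=R[T_1,\dots,T_n]$. For $m\in\Z_{\geq0}^n$ not divisible by $p$, let $j(m)$ be the least index $j$ with $p\nmid m_j$. Consider the pairs $\nu=(m,J)$, where $J$ is a set of indices $j\neq j(m)$ with $m_j>0$. Put $|\nu|=|J|$ and
\[
\epsilon_\nu=[T^m]\prod_{j\in J}d\log[T_j]\in W\Omega^{|\nu|}_{P/R}.
\]
This form has no poles because $m_j>0$ for $j\in J$. For $v\geq0$ we have
\begin{equation}\label{basis}
w_v(\epsilon_\nu)=T^{p^vm}\prod_{j\in J}d\log T_j,\qquad w_v(d\epsilon_\nu)=T^{p^vm}\,d\log T^m\prod_{j\in J}d\log T_j.
\end{equation}
Since $m_{j(m)}$ is a unit in $R$, the forms \eqref{basis} together with $1$ are an $R$-basis of $\Omega^*_{P/R}$.

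\begin{Prop}\label{free}
Assume that $R$ is $p$-torsion-free, or is the quotient of such a ring by one element. Let $E^i=\bigoplus_{|\nu|=i}\E$, with an additional summand $W(R)$ if $i=0$. Then the forms $\epsilon_\nu$ and $1$ induce isomorphisms $E^i/V^rE^i\simeq\M^i_r(P)$. In particular, $E^i\to\M^i(P)$ is an isomorphism on $\Lie$.
\end{Prop}

\begin{proof}
By Lemma~\ref{formal}(ii), we may assume that $R$ is $p$-torsion-free. The forms $w_v(d\epsilon_\nu)$ vanish in $\M^*_1(P)$, so the map is surjective for $r=1$. By Lemma~\ref{formal}(i), it is surjective for all $r$.

By \eqref{ghost}, the ghost maps induce maps
\[
w_l\colon\M^i_r(P)\to(\Omega^i_{P/R}/d\Omega^{i-1}_{P/R})[1/p],\qquad l<r.
\]
Exact forms lie in the span of the $w_v(d\epsilon_\nu)$, so $w_0$ is injective on $E^i/VE^i$. A non-zero element of $E^i/V^rE^i$ has the form $V^ly$ with $l<r$ and $y\notin VE^i$. Its $l$-th ghost component is $p^lw_0(y)\neq0$.
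\end{proof}

\subsection{Smooth algebras}
We say that a functor satisfies \emph{Zariski descent} if the augmented \v{C}ech complex of every finite affine open cover of an affine is exact.

\begin{Lemma}\label{charp}
Let $R_0$ be an $\mathbb F_p$-algebra and $S_0$ a smooth $R_0$-algebra. Then $\M^i_1(S_0)$ is flat over $R_0$, and $F\colon\Fr^*\M^i_1(S_0)\to\M^i_1(S_0)$ is injective with flat cokernel. On smooth algebras, $\M^i_1$ agrees with $L\M^i_1$ and satisfies Zariski descent.
\end{Lemma}

\begin{proof}
Let $Z^i$ and $B^i_1$ be the closed and the exact forms in $\Omega^i=\Omega^i_{S_0/R_0}$, and let $C^{-1}\colon\Fr^*\Omega^i\simeq Z^i/B^i_1$ be the Cartier isomorphism. Define $B^i_{n+1}\supset B^i_1$ inductively as the preimage in $Z^i$ of $C^{-1}(\Fr^*B^i_n)$.

The ring map $F\colon W_2\Omega^*\to Z^*/B^*_1$ is restriction followed by $C^{-1}$, as one checks on the generators $[x]$, $Vx$, $d[x]$ and $dVx$. Since $F^ndV^n=d$, induction shows that $B^i_{n+1}$ is the $R_0$-span of $F^ndW_{n+1}\Omega^{i-1}$. Thus $\M^i_1(S_0)=\varinjlim_n\Omega^i/B^i_n$.

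We have functorial exact sequences
\begin{gather*}
0\to Z^i\to\Omega^i\to B_1^{i+1}\to0,\qquad0\to B^i_1\to Z^i\to\Fr^*\Omega^i\to0,\\
0\to\Fr^*(\Omega^i/B^i_n)\xrightarrow{C^{-1}}\Omega^i/B^i_{n+1}\to B_1^{i+1}\to0.
\end{gather*}
Descending induction on $i$, followed by induction on $n$, shows that all terms are flat over $R_0$. Here the induction on $n$ starts from $B^i_0=0$. The colimit of the last sequence gives the assertion about $F$.

The functors $\Omega^i$ agree with $L\Omega^i$ on smooth algebras and satisfy Zariski descent. These properties pass from two terms of a short exact sequence to the third. They are preserved by filtered colimits and, by flatness, by $\Fr^*$. Ascending induction on $i$ and then on $n$ finishes the proof.
\end{proof}

\begin{Prop}\label{smooth}
Let $R$ be $p$-complete and $p$-torsion-free, or a perfect field of characteristic $p$. Let $S$ be a $p$-completely smooth $R$-algebra. Then $\hM^i(S)$ is $V$-complete and $p$-complete, and
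\[
\Lie L\M^i(S)\otimes^L_RR/p\simeq\Lie\hM^i(S)\otimes^L_RR/p\simeq\M^i_1(S/pS).
\]
Moreover, $\hM^i$ satisfies Zariski descent, and it vanishes when $i$ exceeds the relative dimension.
\end{Prop}

\begin{proof}
Proposition~\ref{free} gives $\Lie L\M^i=L\M^i_1$ and exact triangles
\[
L\M^i_r(S)\xrightarrow{V}L\M^i_{r+1}(S)\to L\M^i_1(S).
\]
Together with Lemma~\ref{charp}, it also gives
\[
L\M^i_1(S)\otimes^L_RR/p=L\M^i_1(S/pS)=\M^i_1(S/pS).
\]
If $R$ is $p$-torsion-free, it follows that each $L\M^i_r(S)/p$ is discrete. If $R$ is a field, each $L\M^i_r(S)$ is discrete and killed by $p^r$. In both cases the $p$-completion of $L\M^i_r(S)$ is discrete, and by Lemma~\ref{formal}(iii) it is the classical $p$-completion of $\M^i_r(S)$.

The completed triangles are therefore short exact sequences. Their limit over $r$ shows that $\hM^i(S)$ is $V$-complete, with Lie algebra $L\M^i_1(S)^\wedge_p$. By completeness, the last two assertions can be checked on $\M^i_1(S/pS)$.
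\end{proof}

For a smooth formal scheme $X$ over $R$, we thus obtain $R\Gamma(X,\hM^i)\in D(\E)$, computed by the \v{C}ech complex of any finite affine open cover.

\subsection{The case of a perfect field}

\begin{Lemma}\label{field}
Let $Y$ be smooth and proper over a perfect field $k$. If all $H^j(Y,W\Omega^{i-1})$ are finitely generated over $W(k)$, then $R\Gamma(Y,W\Omega^i)\to R\Gamma(Y,\hM^i)$ is an isomorphism.
\end{Lemma}

\begin{proof}
We use the following facts on an affine open subset (see \cite[I.3]{Il} or \cite{BLM}). The complex $W\Omega^*$ is $p$-torsion-free, $VF=p$, $d^{-1}(p^nW\Omega^*)=F^nW\Omega^*$, and the kernel of $W\Omega^*\to\Omega^*$ is $VW\Omega^*+dVW\Omega^*$. We claim that the maps $x\mapsto F^sdx$, for $s\geq0$, give an exact sequence
\[
0\to\varinjlim_VW\Omega^{i-1}/F\to W\Omega^i/V\to\M^i_1\to0.
\]
Exactness in the middle holds because $[a]F^sdx=F^sd([a^{p^{-s}}]x)$ for $a\in k$. For injectivity, suppose that $F^sdx=Vy$. Then $dy=FdVy=0$, so $y=F^{s+1}z$ for some $z$. Hence $F^sdx=pF^sz$, so $dx=pz$, and $x$ lies in the image of $F$.

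The groups $H^j(Y,W\Omega^{i-1}/F)$ have finite length by hypothesis, and they are derived $V$-complete. So $V$ is nilpotent on them, and the first term of the sequence has no cohomology. The map in the statement is therefore an isomorphism on $\Lie$. Both sides are $V$-complete.
\end{proof}

\section{The de~Rham--Witt comparison}

In this section, we prove Theorem~\ref{prismatic}. We keep its notation, and first consider a polynomial algebra $P=R[T_1,\dots,T_n]$.

\subsection{The comparison map}
As in \cite[Section~11]{BMS} and \cite{Mo}, we use Bockstein differentials. For an invertible ideal $J\subset A$, they make
\[
H^*(J)=\bigoplus_iH^i(\Prism_P\otimes^L_AJ^i/J^{i+1})
\]
a differential graded algebra, with differential $\beta$. An inclusion $J\subset J'$ induces a map $H^*(J)\to H^*(J')$ of such algebras. If $\phi(J)$ is invertible, Frobenius induces a map $H^*(J)\to H^*(\phi(J))$. By the Hodge--Tate comparison \cite[Theorem~6.3]{BS}, $H^*(I)$ is the de~Rham complex $\Omega^*_{P/R}\widehat\otimes_RA/I$.

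We have $H^i(I_r)=H^i(\Prism_P\{i\}\otimes^L_AA/I_r)$. For $j<r$, divide the natural map $I_r/I_r^2\to\phi^j(I)/\phi^j(I)^2$ by $p^{r-1-j}$. This identifies $A\{1\}/\phi^j(I)$ with $\phi^j(I)/\phi^j(I)^2$ after inverting $p$, independently of $r$. Using these identifications and \eqref{CRT}, we get an isomorphism of graded rings
\[
H^*(I_r)[1/p]\simeq\prod_{0\leq j<r}H^*(\phi^j(I))[1/p].
\]
It carries the differential to $p^{-(r-1-j)}\beta$ on the $j$-th factor. By \eqref{ghost}, the formula
\begin{equation}\label{lambda}
\lambda_r(\omega)=\bigl(\phi^j(w_{r-1-j}(\omega))\bigr)_{0\leq j<r}
\end{equation}
therefore defines a functorial map of differential graded algebras $\lambda_r\colon W_r\Omega^*_{P/R}\to H^*(I_r)[1/p]$.

\begin{Prop}\label{structure}
The groups $H^i(I_r)$ are $p$-torsion-free, and $\lambda_r$ takes values in $H^*(I_r)$. The classes $\lambda_r(\epsilon_\nu)$ identify $\Prism_P$ with the $(p,I)$-completion of
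\begin{equation}\label{model}
A\oplus\bigoplus_{\nu}\bigoplus_{r\geq1}\bigl[A\xrightarrow{\xi_r}A\bigr],
\end{equation}
where the summand indexed by $(\nu,r)$ lies in degrees $|\nu|$ and $|\nu|+1$.
\end{Prop}

\begin{proof}
The complex $\Prism_P$ is computed by a \v{C}ech--Alexander complex $B^\bullet$ \cite[Section~4]{BS}. Its terms are prisms which are $(p,I)$-completely flat over $A$, hence transversal. Proposition~\ref{Molokov} gives maps $W_r(P)\to W_r(B^\bullet/I)\to B^\bullet/I_r$, and so a ring map $W_r(P)\to H^0(I_r)$ lifting \eqref{lambda} in degree zero. Since $W_r\Omega^*_{P/R}$ is generated by $W_r(P)$, every value of $\lambda_r$ lifts to $H^*(I_r)$.

Represent $\Prism_P$ by a K-flat complex of free $A$-modules with differential $\partial$. Choose a lift of $\lambda_r(\epsilon_\nu)$ to $H^{|\nu|}(I_r)$, and represent it by $\xi_r^{|\nu|}y_{\nu,r}$, where $\partial y_{\nu,r}=\xi_rz_{\nu,r}$. Its Bockstein is represented by $\xi_r^{|\nu|+1}z_{\nu,r}$ and lifts $\lambda_r(d\epsilon_\nu)$. The cochains $1$, $y_{\nu,r}$ and $z_{\nu,r}$ define a map from \eqref{model} to $\Prism_P$.

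Reduce this map modulo $I$. The differential of \eqref{model} becomes zero. The group $H^*(I)$ is $p$-torsion-free, and $\xi_r$ generates $A\{1\}/I_r$. So the component $j=0$ of \eqref{lambda} shows that $y_{\nu,r}$ and $z_{\nu,r}$ reduce, up to units, to $w_{r-1}(\epsilon_\nu)$ and $w_{r-1}(d\epsilon_\nu)$. Together with $1$, these are the basis \eqref{basis}. By derived Nakayama, the map is an isomorphism after $(p,I)$-completion.

The kernel and cokernel of $\xi_s$ on $A/I_r$ are both isomorphic to $A/I_{\min(r,s)}$. Hence $H^i(I_r)$ is a $p$-completed direct sum of such modules, and it is $p$-torsion-free.
\end{proof}

\begin{Lemma}\label{forms}
The identities \eqref{identities} hold for all $x\in W\Omega^i_{P/R}$. The last of them is understood as an equality in $H^i(\phi(I_r))$.
\end{Lemma}

\begin{proof}
The first two identities can be checked after inverting $p$, where they follow from \eqref{ghost} and \eqref{lambda}. The two sides of the third are maps of differential graded algebras $W_{r+1}\Omega^*_{P/R}\to H^*(\phi(I_r))$. They agree in degree zero, by \eqref{identities} for the prisms $B^\bullet$. Hence they agree.
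\end{proof}

\subsection{The comparison for polynomial algebras}
Put
\[
Q(S)=(\Prism_S\otimes^L_AU)^\wedge_p.
\]
Elements $t\in A\{-i\}$ and $b\in U_r$ define an $A$-linear map $tb\colon A\{i\}/I_r\to U$. We obtain a pairing
\begin{equation}\label{pairing}
N_A\{-i\}\times W\Omega^i_{P/R}\to H^iQ(P),\qquad\langle t\otimes be_r,\omega\rangle=tb\cdot\lambda_r(\omega).
\end{equation}
It is functorial in $P$ and in the prism. By Lemma~\ref{forms} and Definition~\ref{bimodule}, it is $\E$-balanced. It commutes with Frobenius, by the last identity of \eqref{identities} and the description of the Frobenius of $A\{-1\}$ in Section~\ref{transversal}.

\begin{Prop}\label{poly}
The pairing \eqref{pairing} induces an isomorphism
\[
\bigl(N_A\{-i\}\otimes^L_\E\M^i(P)\bigr)^\wedge_p\simeq H^iQ(P).
\]
\end{Prop}

\begin{proof}
Modulo $p$, each $\xi_r$ is a positive power of $\xi$, and $U/p=(A/p)[1/\xi]/(A/p)$. Therefore
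\begin{equation}\label{divisible}
0\to U_r/p\to U/p\xrightarrow{\xi_r}U/p\to0
\end{equation}
is exact. In particular, $\xi_r$ is surjective on $U^\wedge_p$.

We first show that the pairing kills exact forms. Represent $\lambda_r(\eta)$ by $\xi_r^{i-1}y$ with $\partial y=\xi_rz$. Then $\langle t\otimes be_r,d\eta\rangle$ is represented by $z\otimes b'$ for some $b'\in U_r$. Write $b'=\xi_rb''$ in $U^\wedge_p$. Then $z\otimes b'=\partial(y\otimes b'')$, so the class vanishes in $Q(P)$. Since the pairing is balanced, $\langle t\otimes be_r,-\rangle$ factors through $\M^i_r(P)$. This gives the map in the statement.

By Proposition~\ref{structure} and \eqref{divisible}, the cochains $1$ and $y_{\nu,r}$ identify $Q(P)$ with the $p$-completion of
\[
U\oplus\bigoplus_\nu\bigoplus_{r\geq1}U_r[-|\nu|].
\]
These modules are $p$-torsion-free. Hence pairing with the $\epsilon_\nu$ identifies $H^iQ(P)$ with the $p$-completion of $\bigoplus_{|\nu|=i}N_A\{-i\}$, with an additional summand $U$ if $i=0$. By Proposition~\ref{free}, Lemma~\ref{devissage}(i) and Example~\ref{Gm}, the source has the same description.
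\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{prismatic}]
The complex $\Prism_S$ is the $(p,I)$-completed left Kan extension of its values on polynomial algebras \cite[Construction~7.6]{BS}. Each $U_r/p$ is killed by a power of $(p,I)$. Hence $Q(S)$ is the $p$-completed left Kan extension of $P\mapsto Q(P)$.

Extend the canonical filtration $\tau_{\leq i}Q(P)$ in the same way. By Proposition~\ref{poly}, we get a filtration of $Q(S)$, indexed by $i\geq0$ and exhaustive after $p$-completion, with graded pieces
\[
\bigl(N_A\{-i\}\otimes^L_\E L\M^i(S)\bigr)^\wedge_p[-i].
\]
By Proposition~\ref{smooth} and Lemma~\ref{devissage}(i), we may replace $L\M^i(S)$ by $\hM^i(S)$. In particular, the filtration is finite. By Lemmas~\ref{charp} and~\ref{devissage}(ii), its $i$-th graded piece is concentrated in degree $i$. So it is the canonical filtration of $Q(S)$. This proves~(i).

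Consider the Frobenius-equivariant exact sequence $0\to A\to\bigcup_rI_r^{-1}\to U\to0$. Modulo $p$, the element $\xi$ acts invertibly on the middle term. Hence
\begin{equation}\label{recover}
\Prism_S\simeq Q(S)^\wedge_{(p,I)}[-1].
\end{equation}
We filter $\Prism_S$ by the complexes $(\tau_{\leq i}Q(S))^\wedge_{(p,I)}[-1]$. By~(i), the graded pieces are $\D_A(\hM^i(S))\{-i\}[-i]$. The functor $\D_A$ is exact, so it commutes with finite \v{C}ech complexes. The filtration therefore satisfies Zariski descent, and taking sections over $X$ gives~(ii).
\end{proof}

\section{The \'etale comparison}

In this section, we prove Theorem~\ref{etale}. Let $A=A_{\inf}(\cO_C)$ and $I=\ker\theta$. For a complex $N$ of $A$-modules with a semilinear endomorphism $\phi$, put
\[
\mathcal E_n(N)=\fib\bigl(\phi-1\colon N^\wedge_{(p,I)}[1/\xi]/p^n\to N^\wedge_{(p,I)}[1/\xi]/p^n\bigr).
\]
We need three known properties of this functor.
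\begin{enumerate}[(a)]
\item It commutes with colimits \cite[Lemma~9.2]{BS}.
\item It carries $R\Gamma_{\Prism}(X_{\cO_C}/A)$ to $R\Gamma_{\text{\'et}}(X_C,\Z/p^n)$, canonically \cite[Theorem~9.1]{BS}.
\item One has $\mathcal E_n(N\{-i\})=\mathcal E_n(N)(-i)$. Indeed, the prismatic logarithm $\Z_p(1)\to A\{1\}$ is Frobenius-invariant and becomes an isomorphism after extending scalars to $A[1/\xi]/p^n$ \cite[Sections~2.5--2.6]{BL}.
\end{enumerate}

It remains to compute $\mathcal E_n(N_A)$.

\begin{Prop}\label{Kummer}
There are isomorphisms $\mathcal E_n(N_A)(1)\simeq\hW(\cO_C)/p^n$ of right $\E$-modules, compatible with $G_K$ and with change of $n$.
\end{Prop}

\begin{proof}
We first show that $\mathcal E_n(N_A)$ is discrete, for which we may take $n=1$. Use the generators $\xi_r^{-1}e_r$. Then $(N_A)^\wedge_{(p,I)}[1/\xi]/p$ is the space of null sequences $(a_r)$ in $C^\flat$, modulo the sequences $(\xi_rc_r)$ with $c_r\to0$. Frobenius is given by $\phi(a)_1=0$ and $\phi(a)_{r+1}=\xi a_r^p$. Finite sequences vanish in the quotient, so every class has a representative $a$ with entries in $\cO_{C^\flat}$. The series $\sum_j\phi^j(a)$ then converges. Hence $\phi-1$ is surjective.

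We now identify both sides with a third module. Take $R=\cO_C$. For a finitely generated polynomial $\cO_C$-algebra $P$ with $p$-completion $\widehat P$, put
\[
\mathcal K(P)=H^1_{\text{\'et}}(\Spec\widehat P[1/p],\mu_{p^n})=\widehat P^\times/(\widehat P^\times)^{p^n}.
\]
The equality holds because Tate algebras are factorial and $C^\times$ is divisible. Let
\[
H=\varinjlim_r\Hom(W_r,\mathcal K),
\]
where $\Hom$ denotes additive natural transformations. This is a right $\E$-module with an action of $G_K$. Consider the map
\[
\mathrm{ev}\colon\bigoplus_{m\geq1,\ p\nmid m}H\to\mathcal K(\cO_C[T]),\qquad(h_m)\mapsto\sum_mh_m([T^m]).
\]

\emph{The map $\mathrm{ev}$ is injective.} The group of big Witt vectors $1+tP[[t]]$ is naturally isomorphic to $\prod_{p\nmid m}W(P)$, with $1-at$ corresponding to $([a^m])_m$. A family $(h_m)$ thus defines an additive transformation $h$ on big Witt vectors, which factors through truncation modulo $t^{l+1}$ for some $l$. It is determined by its value on $1+a_1t+\dots+a_lt^l$ over $\cO_C[a_1,\dots,a_l]$. Embed this ring in $\cO_C[T_1,\dots,T_l]$ as the symmetric polynomials, so that the element becomes $\prod_j(1-T_jt)$.

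If $\mathrm{ev}(h_m)=0$, then $h$ kills this product. So it suffices to see that the embedding is injective on $\mathcal K$. Let $f$ be a symmetric unit with $f(0)=1$ which is a $p^n$-th power. It has a unique $p^n$-th root with value $1$ at the origin. That root is symmetric, as required.

It follows that a map $\alpha\colon H'\to H$ is an isomorphism as soon as $\mathrm{ev}\circ\bigoplus_m\alpha$ is one. We construct two such maps.

\emph{The first map.} For $x\in W(P)$, the pairing \eqref{pairing} gives a Frobenius-equivariant map $N_A\to H^0Q(P)\to Q(P)$. By~(b) and \eqref{recover}, it induces a map $\mathcal E_n(N_A)(1)\to\mathcal K(P)$. This construction is additive in $x$ and $\E$-balanced. The colimit of $N_A$ along $V$ is zero, so by~(a) every element of $\mathcal E_n(N_A)$ is killed by a power of $V$. We obtain an $\E$-linear map $\alpha\colon\mathcal E_n(N_A)(1)\to H$.

By the proof of Proposition~\ref{poly}, pairing with $1$ and the $[T^m]$ identifies $Q(\cO_C[T])$ with the $p$-completion of $U\oplus\bigoplus_{p\nmid m}N_A$. Also $\mathcal E_n(U)=\Z/p^n[1]$. So $\mathrm{ev}\circ\bigoplus_m\alpha$ is an isomorphism, again by~(a).

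\emph{The second map.} Let $\AH$ be the Artin--Hasse exponential, and put $\AH(\sum V^j[y_j])=\prod\AH(y_j)$. The classical pairing
\[
\hW(\cO_C)\times W(P)\to\widehat P^\times,\qquad(w,x)\mapsto\AH(wx),
\]
is biadditive. It is $\E$-balanced because $\AH(Vy)=\AH(y)$. For fixed $w$, the components of $F^jw$ vanish modulo $p^{n+2}$ when $j$ is large, and units congruent to $1$ modulo $p^{n+2}$ are $p^n$-th powers. We obtain an $\E$-linear map $\alpha'\colon\hW(\cO_C)/p^n\to H$.

Every unit of $\cO_C\langle T\rangle$ with constant term $1$ is uniquely a product $\prod_{l\geq1}\AH(a_lT^l)$ with $a_l\in\mathfrak m_C$ tending to zero. Equivalently, it is uniquely a product $\prod_{p\nmid m}\AH(w_m[T^m])$ with $w_m\in\hW(\cO_C)$ tending to zero. A sufficiently remote tail of this product is a $p^n$-th power. Hence $\mathrm{ev}\circ\bigoplus_m\alpha'$ is an isomorphism.

Both $\alpha$ and $\alpha'$ are compatible with $G_K$ and with change of $n$. Since $\hW(\cO_C)$ is $p$-torsion-free, its ordinary and derived quotients by $p^n$ agree.
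\end{proof}

\begin{proof}[Proof of Theorem~\ref{etale}]
Let $M\in D(\E_{\cO_K})$. Property~(a) and Proposition~\ref{Kummer} give
\[
\mathcal E_n(\D_A(M))\simeq\mathcal E_n(N_A)\otimes^L_\E M[-1]\simeq(T_pM/p^n)(-1).
\]
Take $R=\cO_K$ in Theorem~\ref{prismatic}(ii). The filtration is $G_K$-equivariant, by functoriality in the prism. Apply $\mathcal E_n$, use~(b) and~(c), and pass to the limit over $n$.
\end{proof}

\section{Hodge--Witt reduction}

In this section, $R=\cO_K$, and $W=W(k)$ has Frobenius $\sigma$. We first characterize complexes of $p$-divisible formal groups among complexes of Cartier modules, and then prove Theorem~\ref{HW}.

\subsection{Complexes of finite height}
The ideals $V^r\E_k$ of $\E_k$ are two-sided. For $M\in D(\E)$ we define its special fibre
\[
M_k=R\varprojlim_r(\E_k/V^r\E_k)\otimes^L_\E M\in D(\E_k).
\]
It is $V$-complete, and $\Lie M_k=k\otimes^L_{\cO_K}\Lie M$. Comparing Lie algebras, we find that $M(G)_k=M(G_k)$ for a formal group $G$. In the same way, Proposition~\ref{smooth} and Lemmas~\ref{formal}(ii) and~\ref{charp} give
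\begin{equation}\label{special}
R\Gamma(X,\hM^i)_k\simeq R\Gamma(X_k,\hM^i).
\end{equation}

\begin{Prop}\label{height}
Let $M\in D(\E)$ be $V$-complete and $p$-complete. Then $M\simeq M(G^\bullet)$ for a bounded complex $G^\bullet$ of $p$-divisible formal groups if and only if $\bigoplus_jH^j(M_k)$ is finitely generated over $W$.
\end{Prop}

\begin{proof}
The condition is clearly necessary. For the converse we use the following observation. If $N$ is $V$-complete and $\Lie N\in D^{\leq0}$, then
\begin{equation}\label{lifting}
H^0(N)\to H^0(N_k)\ \text{is surjective}.
\end{equation}
Indeed, the fibre of $N\to N_k$ is $V$-complete with Lie algebra $\mathfrak m_K\otimes_{\cO_K}\Lie N$, so it lies in $D^{\leq0}$.

Assume the condition. Then $\Lie M_k$ has finite-dimensional total cohomology, so the $p$-complete complex $\Lie M$ is perfect. After a shift, it has Tor-amplitude in $[-a,0]$. We show by induction on $a$ that $G^\bullet$ exists in degrees $[-a,0]$. If $a=0$, then $M=M(G)$ by Theorem~\ref{Cartier}, and $G$ is $p$-divisible by the condition.

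Let $a>0$. By \eqref{lifting}, there are $x_1,\dots,x_g\in H^0(M)$ whose images $\bar x_j$ generate $H^0(M_k)$ over $W$. They generate $H^0(\Lie M)$ by Nakayama's lemma. So the fibre $N$ of the corresponding map $\E^g\to M$ has $\Lie N\in D^{\leq0}$. Write
\[
F\bar x_j-V\bar x_j=\sum_l\gamma_{jl}\bar x_l,\qquad\gamma_{jl}\in W.
\]
The rows of the matrix $\Theta_0=F-V-\gamma$ lift from $\E_k^g$ to $H^0(N_k)$, and then to $H^0(N)$ by \eqref{lifting}. We get a lift $\Theta\colon\E^g\to\E^g$ of $\Theta_0$ and a map from its cone to $M$. This map extends to the $p$-completion $M'$ of the cone.

The complex $M'$ is $V$-complete and $p$-complete. Its special fibre has Lie algebra the cone of $F-\gamma$ on $k[F]^g$, which is $k^g$. Hence $\Lie M'$ is free of rank $g$, and $M'=M(G)$ for a formal group $G$.

The module $M(G_k)$ has generators $y=(y_j)$ with $Fy=Vy+\gamma y$. Applying $V$ gives $V^2y=py-\sigma^{-1}(\gamma)Vy$. So the $W$-span of the $y_j$ and the $Vy_j$ is stable under $V$, and it surjects onto each of the finite length modules $M(G_k)/V^r$. It is therefore all of $M(G_k)$, and $G$ is $p$-divisible.

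The cone $M''$ of $M(G)\to M$ satisfies the hypotheses, and $\Lie M''$ has Tor-amplitude in $[-a,-1]$. By induction, $M''$ is a complex of the required kind in degrees $[-a,-1]$. The boundary map $M''\to M(G)[1]$ is then represented by a map of complexes, and its shifted cone represents $M$.
\end{proof}

Let $\mathfrak S=W[[u]]$ be the Breuil--Kisin prism, with $\phi(u)=u^p$ and $\mathfrak S/\xi=\cO_K$.

\begin{Lemma}\label{BK}
Let $G$ be a $p$-divisible formal group over $\cO_K$. Then $\D_{\mathfrak S}(M(G))$ is a finite free $\mathfrak S$-module, and the cokernel of its linearized Frobenius is killed by $\xi$.
\end{Lemma}

\begin{proof}
The element $u$ is a non-zero-divisor on $N_{\mathfrak S}$, and $N_{\mathfrak S}/u=\bigoplus_r(p^{-r}W/W)e_r$. By Proposition~\ref{Molokov} for the map of prisms $\mathfrak S\to W$, the reduction of $\lambda_r$ modulo $u$ is $W_r(\cO_K)\to W_r(k)$ followed by $\sigma^{r-1}$. In particular, $\pi_r$ reduces to $p$. It follows that $ap^{-r}e_r\mapsto\sigma(a)V^{-r}$ is a $\sigma$-semilinear isomorphism of right $\E$-modules
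\[
N_{\mathfrak S}/u\simeq\E_k[V^{-1}]/\E_k=\varinjlim_V\E_k/V^r\E_k.
\]
Its derived tensor product with $M(G)$ is $M(G_k)[V^{-1}]/M(G_k)=M(G_k)\otimes\mathbb Q_p/\Z_p$. Hence $\D_{\mathfrak S}(M(G))/u$ is a Frobenius twist of the finite free $W$-module $M(G_k)$. The first claim follows by completeness.

The linearized Frobenius $\phi^*N_{\mathfrak S}\to N_{\mathfrak S}$ is injective with image $\xi N_{\mathfrak S}$, because $\phi(I_r)^{-1}=\xi I_{r+1}^{-1}$. So multiplication by $\xi$ factors through it as a map of bimodules. This gives the second claim.
\end{proof}

\subsection{The main application}

\begin{proof}[Proof of Theorem~\ref{HW}]
If $X_k$ is Hodge--Witt, then \eqref{special} and Lemma~\ref{field} give
\[
R\Gamma(X,\hM^i)_k\simeq R\Gamma(X_k,W\Omega^i),
\]
and Proposition~\ref{height} produces $G_i^\bullet$. Conversely, suppose that all $G_i^\bullet$ exist. Then all $H^j(X_k,\hM^i)$ are finitely generated. Induction on $i$, using Lemma~\ref{field}, shows that they equal $H^j(X_k,W\Omega^i)$. So $X_k$ is Hodge--Witt.

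Part~(i) now follows from Theorem~\ref{etale}, and part~(ii) from Theorem~\ref{prismatic} and Lemma~\ref{BK}. By~(i), the Galois module in~(iii) is a subquotient of $G_i^{m-i}[p^n](C)$. Taking scheme-theoretic closures shows that it extends to a finite flat group scheme \cite[Section~2]{Ra}.

It remains to prove~(iv). By the Hodge--Witt decomposition \cite[IV.4.5]{IR}, the groups $H^j(X_k,W\Omega^i)$ are direct summands of crystalline cohomology, so they are torsion-free. Let $f\colon G\to G'$ be a differential of $G_i^\bullet$. By~(i), the cokernel of $M(f_k)$ is torsion-free. Let $h$ be the height of $G$ and $\rho$ the rank of $M(f_k)$. By the crystalline comparison for $p$-divisible groups \cite{Fo}, $\rho$ is also the rank of $T_pf$.

The kernel of $f$ on $G[p^n]$ is a finite group scheme. Its special fibre has order $p^{n(h-\rho)}$, by Dieudonn\'e theory, and its generic fibre has at least this order. Hence it is flat of order $p^{n(h-\rho)}$. So $\ker f$ is a $p$-divisible subgroup of $G$, and $G/\ker f$ is a $p$-divisible subgroup of $G'$.

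Consequently, the cohomology sheaves $\Phi^{i,j}$ of $G_i^\bullet$ are connected $p$-divisible groups, and their formation commutes with passage to the special fibre. The functors $T_p$ and $\Lie$ are exact on short exact sequences of such groups, and therefore so is $G\mapsto M(G)$. We conclude that
\[
H^j(X,\hM^i)=M(\Phi^{i,j}),\qquad H^{i+j}\bigl(\gr_iR\Gamma_{\text{\'et}}(X_C,\Z_p)\bigr)=T_p\Phi^{i,j}(-i-1).
\]
The last group is a lattice in a crystalline representation with slopes in $[i,i+1)$. There are no non-zero equivariant maps between such lattices for different $i$. So the spectral sequence of the filtration degenerates, which gives~(iv).
\end{proof}

\begin{Ex}
Let $X$ be a K3 surface over $\cO_K$ whose special fibre has finite height $h\geq2$. Then $\Phi^{0,2}$ is the formal Brauer group, and $\Phi^{1,1}$ has height $22-h$ and dimension $21-h$. Theorem~\ref{HW} gives an exact sequence
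\[
0\to T_p\Phi^{0,2}(-1)\to H^2_{\text{\'et}}(X_C,\Z_p)\to T_p\Phi^{1,1}(-2)\to0.
\]
\end{Ex}

\begin{Rem}
Theorem~\ref{HW}(iii) fails without the Hodge--Witt hypothesis, whatever filtration is used. Let $p$ be odd, and let $X$ be the square of an elliptic curve over $\Z_p$ with supersingular reduction. Let $\omega_2$ be a fundamental character of level two. Then $\omega_2^{-2}$ occurs in the action of inertia on $H^2_{\text{\'et}}(X_C,\mathbb F_p)$. By \cite{Ra}, a power $\omega_2^a$ can occur in a Tate twist of a finite flat group scheme over $\Z_p$ only if $a\equiv0,\pm1\pmod{p+1}$. Theorems~\ref{prismatic} and~\ref{etale} still apply to this $X$.
\end{Rem}

\end{document}
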